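\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\p}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[$V$-solitons across critical levels]
{$V$-soliton metrics and K\"ahler-Ricci flow\\ across critical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
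\tableofcontents

\section{Introduction}

In this paper, we extend the correspondence of La Nave and Tian between $V$-soliton metrics and the K\"ahler-Ricci flow across the critical values of the moment map. These are the values at which the quotient is flipped or contracted and the flow becomes singular.

More precisely, let $(M,\omega_0)$ be a compact K\"ahler manifold, or orbifold, with a holomorphic Hamiltonian circle action generated by $V$. An invariant K\"ahler metric $\omega$ with moment map $\mu$ is a {\bf $V$-soliton metric} if
\begin{equation}\label{soliton}
\Ric(\omega)+\ddb\left(\log|V|^2_\omega+f(\mu)\right)=\lambda\omega .
\end{equation}
The main result of \cite{LT} (Theorems 3.7 and 3.8 there, cf. also \cite{ADL}) concerns an interval of \emph{regular} values of $\mu$. Over such an interval the reduced metrics $h_\tau$ on $X_\tau=\mu^{-1}(\tau)/S^1$ solve
\begin{equation}\label{flow}
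\p_t h=-\Ric(h)+\lambda h
\end{equation}
after a change of time, and a smooth solution of \eqref{flow} in a suitable class lifts to a $V$-soliton. In \cite[Sections 5.1 and 5.2]{LT}, La Nave and Tian proposed to solve a boundary value problem for \eqref{soliton} on a region containing zeros of $V$, and to use it to follow the flow through flips. They expected the solution to be $C^{1,1}$, and smooth off the zeros.

Our first result (cf. Theorem \ref{main}) carries this out. Let $a<b$ be regular values, with any number of critical values between them. Assume the cohomological condition \eqref{hyp}, and that no critical set in between has Morse index two. Then every K\"ahler metric in the reduced class on $X_a$ is, for suitable $f$, the reduction of a $V$-soliton defined on the whole region $a\le\mu\le b$. This soliton is unique up to the $\CC^*$-action. It satisfies
\begin{equation}\label{C11}
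0\le\omega\le C\omega_0
\end{equation}
across the zeros of $V$, and it is a smooth K\"ahler metric everywhere else. Thus the flow, together with all of its surgeries between $a$ and $b$, is the reduction of a single metric. Data are prescribed at the level $a$ only. The condition on the index cannot be dropped (cf. Remark \ref{index}).

In the second part of the paper, we use \eqref{C11} to study the surgeries. We show that, as $\tau$ decreases to a critical value, $(X_\tau,h_\tau)$ converges in the Gromov-Hausdorff sense to the metric completion of the smooth part of the critical quotient (cf. Theorem \ref{GH}). As a consequence, the K\"ahler-Ricci flow is continuous through blow-downs with smooth centers of any dimension and through standard flips, with no symmetry assumption on the metric (cf. Corollary \ref{flips}).

Such continuity was conjectured by Song and Tian \cite{ST}. The limit from the left at the first singular time of a smooth flow is now understood, by the work of Jian-Song \cite{JS} and Li-Zhang \cite{LZ} (cf. \cite{So}, \cite{Guo} for earlier cases). We quote their results for that half of Corollary \ref{flips} when the center has positive dimension. As far as we know, the limit from the right had been identified only when a projective space of codimension one is contracted to a point \cite{SW}, under Calabi symmetry \cite{SY}, \cite{So}, or under assumptions on the tangent flow (cf. \cite{CHL}). The case of flips without symmetry is explicitly left open in \cite{So}.

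The closest earlier work on the equation itself is that of C. Li \cite{Li}. He studied, on closed manifolds, the perturbation of \cite{LT} in which $|V|^2$ is replaced by $\epsilon+|V|^2$. He bounded the Laplacian of the potential in terms of its $C^0$-norm and $\sup|V|^2_\omega$, and removed the second dependence when $\lambda=-1$ or $\omega_0$ has positive bisectional curvature. We use the same perturbation, and Lemma \ref{trace} adapts his computation. We add three things. First, the unknown moment map serves as a time function in the maximum principle, and this closes the second order estimate for every $\lambda$. Second, the initial metric is imposed through a zeroth order term on a closed orbifold, so that no boundary estimates are needed. Third, we prove that the moment map of the limit is strictly increasing along gradient lines, which is the key to its smoothness. The scheme is close in spirit to Ilmanen's elliptic regularization of the mean curvature flow \cite{Il}.

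\section{K\"ahler quotients and Legendre transforms}

\subsection{K\"ahler quotients and critical levels}\label{quot}

Throughout, $(M,\omega_0)$ is a compact connected K\"ahler orbifold of dimension $m=n+1\ge2$ with an effective holomorphic Hamiltonian $S^1$-action. Smoothness is understood in uniformizing charts. All functions and forms on $M$ are $S^1$-invariant. We write $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, $\Ric=-\ddb\log\det g$ and $R=\tr_\omega\Ric$.

Let $\xi$ be the holomorphic generator of the induced $\CC^*$-action, so that $V=\sqrt{-1}(\xi-\bar\xi)$. The moment map satisfies $\p_{\bar j}\mu_0=g_{0,i\bar j}\xi^i$. For a function $u$, set
$$\omega_u=\omega_0+\ddb u,\qquad \mu_u=\mu_0+\xi u,\qquad y_u=|\xi|^2_{\omega_u}=\xi\mu_u .$$
A \emph{flow line} is a curve $s\mapsto e^{s/2}\cdot x$, $s\in\RR$. Along it $\xi=d/ds$ on invariant functions. If $\omega_u>0$, then $\mu_u$ is strictly increasing on nonconstant flow lines. It equals $\mu_0$ at their end points, which are zeros of $\xi$. Hence the range of $\mu_u$ on each flow line is independent of $u$. In particular $|\xi u|\le\operatorname{osc}\mu_0$, and for regular $\tau$ the complex orbifold $X_\tau$ is independent of $u$. It is also independent of $\tau$ in an interval of regular values.

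For a critical value $T$ in the interior of $\mu_0(M)$, let $X^\circ_T$ be the complement of the zeros of $\xi$ in $X_T$. The flow lines identify it with a connected dense open subset of $X_\tau$ for $\tau$ near $T$. Near a zero $p$ at level $T$ there are coordinates $(x^-,x^+,x^0)$ in which
$$\xi=\sum_{j=1}^{n_+}k_j^+x^+_j\frac{\p}{\p x_j^+}-\sum_{j=1}^{n_-}k_j^-x^-_j\frac{\p}{\p x_j^-},\qquad k_j^\pm>0,\quad n_\pm\ge1 .$$
The Morse index of $\mu_0$ at $p$ is $2n_-$. Write $x_j^\pm=(r_\pm)^{k_j^\pm}\theta_j^\pm$ with $\theta^\pm$ in the unit spheres, and put $\rho=r_+r_-$. Then $\theta^\pm$, $\rho$ and $x^0$ are constant on flow lines. We work in the box $r_\pm\le1$, $|x^0|\le1$.

\begin{lemma}\label{box}
Let $\mu$ be a continuous function on the box, equal to $T$ at the zeros of $\xi$ and strictly increasing on the other flow lines. For each $\delta\in(0,1)$ there is $\rho_0>0$ such that the following holds for $|\tau-T|\le\rho_0$. Every flow line with $0<\rho\le\rho_0$ meets $\{\mu=\tau\}$, and $r_\pm\le\delta$ on $\{\mu=\tau,\ \rho\le\rho_0\}$.
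\end{lemma}

\begin{proof}
We have $\mu>T$ on the compact set $\{r_+=\delta,\,r_-=0\}$ and $\mu<T$ on $\{r_-=\delta,\,r_+=0\}$. For small $\rho_0$, it follows that $\mu>T+\rho_0$ on $\{r_+=\delta,\,\rho\le\rho_0\}$ and $\mu<T-\rho_0$ on $\{r_-=\delta,\,\rho\le\rho_0\}$. The lemma follows by monotonicity.
\end{proof}

\subsection{Legendre transforms}

The following description of reduced metrics is standard (cf. \cite{BG}). Let $z\mapsto x(z)$, $z\in\BB\subset\CC^n$, be a small holomorphic ball transverse to $\xi$. The map $(z,\zeta)\mapsto e^\zeta\cdot x(z)$ is a local uniformization $\BB\times\CC\to M$, which we call a \emph{flow box}. Put $s=\zeta+\bar\zeta$. In a flow box $\omega_0=\ddb\Phi_0(z,s)$ with $\p_s\Phi_0=\mu_0$. So $\Phi=\Phi_0+u$ satisfies $\Phi_s=\mu_u$ and $\Phi_{ss}=y_u$. If $\omega_u>0$, define
$$\psi(z,\tau)=\min_s\left(\Phi(z,s)-\tau s\right).$$
The minimum is attained at the point $s(z,\tau)$ where $\mu_u=\tau$, and
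\begin{equation}\label{leg}
\psi_\tau=-s,\qquad s_\tau=\frac1{y_u},\qquad
h_{i\bar j}:=\psi_{i\bar j}=\Phi_{i\bar j}-\frac{\Phi_{is}\Phi_{s\bar j}}{y_u}.
\end{equation}
Thus $h$ is the reduced metric, that is, the quotient metric on $T^{1,0}M/\CC\xi$, and $\det g=y_u\det h$.

Let $\psi_0$ be the transform of $\Phi_0$. Over an interval $I$ of regular values with quotient $X$, the difference $\varphi=\psi-\psi_0$ is a global function on $X\times I$. Conversely, call $\psi=\psi_0+\varphi$ \emph{admissible} if $\psi_{i\bar j}>0$ and $\psi_{\tau\tau}<0$. Then the inverse transform defines a function $u$, with $\omega_u>0$, on the region swept out by the hypersurfaces $s=-\psi_\tau(z,\tau)$.

\subsection{K\"ahler cuts}\label{cuts}

Let $a'<a<b<b'$ be values of $\mu_0$, where $[a',a]$ and $[b,b']$ consist of regular values. Set
$$M^\circ=\CC^*\cdot\mu_0^{-1}[a,b],\qquad Z=\{\xi=0\}\cap M^\circ .$$
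Add to $\psi_0$ a concave function of $\tau\in(a',b')$ which vanishes near $[a,b]$. Require that, up to smooth functions, it equal $-(\tau-a')\log(\tau-a')$ near $a'$ and $-(b'-\tau)\log(b'-\tau)$ near $b'$. This gives a K\"ahler metric on all of $M^\circ$, with moment image $(a',b')$.

Near $a'$, formula \eqref{leg} shows that $e^s/(\tau-a')$ is a smooth positive function of $(z,\tau)$. So $\tau$ and $\Phi-a's$ are smooth functions of $(z,e^s)$, and similarly near $b'$. Hence the metric extends to a K\"ahler metric on the compact orbifold $M^\circ\cup X_-\cup X_+$, where $X_\pm$ are the divisors $s=\pm\infty$. This is the K\"ahler cut (cf. \cite{BGL}). It uses $\omega_0$ only near $\mu_0^{-1}[a',b']$, and it changes nothing over $[a,b]$.

\section{$V$-soliton metrics across critical levels}

\subsection{The flow on the quotients}

Fix regular values $a<b$ in $\mu_0(M)$. We assume that near $\mu_0^{-1}[a,b]$ there is a volume form $\Omega$ with
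\begin{equation}\label{hyp}
\Ric(\Omega)=\lambda\omega_0,\qquad \dv_\Omega\xi=-\ell(\mu_0),\qquad
\ell(\tau):=c+\lambda\tau>0\ \text{ on }[a,b].
\end{equation}
The first equation says that $2\pi c_1=\lambda[\omega_0]$ there, in Bott-Chern cohomology. It implies the second for some constant $c$. The inequality says that the flow runs in the direction of increasing $\tau$.

In a flow box, \eqref{hyp} means that $\Omega$ has density $e^{-\lambda\Phi_0-cs+H(z)}$ with $H$ pluriharmonic. Here densities are normalized so that $\omega^m$ has density $\det g$. This formula extends $\Omega$ along flow lines to all of $M^\circ$. The {\bf scalar $V$-soliton equation} is
\begin{equation}\label{scalar}
\omega_u^m=y_u\,e^{f(\mu_u)-\lambda u}\,\Omega .
\end{equation}
It implies \eqref{soliton} wherever $\omega_u$ is a smooth K\"ahler metric and $\xi\ne0$. The next lemma is the correspondence of \cite{LT}, written in terms of potentials.

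\begin{lemma}\label{corr}
Where $\omega_u>0$ and $\xi\neq0$, the logarithm of the ratio of the left side of \eqref{scalar} to the right side is
\begin{equation}\label{defect}
\cE(\psi)=\log\det\psi_{i\bar j}+\lambda\psi-\ell(\tau)\psi_\tau-f(\tau)-H .
\end{equation}
If $\cE(\psi)=0$ and $d\tau/dt=\ell(\tau)$, then $h=\ddb\psi$ solves \eqref{flow}, and
\begin{equation}\label{scal}
-\ell^2\psi_{\tau\tau}=R(h)-n\lambda+\ell f' .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $\det g=y_u\det h$ and $\lambda\Phi+cs=\lambda\psi-\ell\psi_\tau$. Applying $\ddb$ in $z$ to $\cE(\psi)=0$ gives \eqref{flow}. Applying $\ell\,\p_\tau$ then gives \eqref{scal}.
\end{proof}

By a \emph{slab} we mean the compact region in $M^\circ$ between two disjoint smooth invariant hypersurfaces, obtained by sliding $\mu_0^{-1}(a)$ and $\mu_0^{-1}(b)$ along the flow lines without changing their order. A slab contains $Z$ in its interior. Our main theorem is the following.

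\begin{theorem}\label{main}
Assume \eqref{hyp}, and assume that $n_-\ge2$ at every point of $Z$. Let $f$ be a smooth convex function on $\RR$. Let $h_a$ be a K\"ahler metric on $X_a$, cohomologous to the reduction of $\omega_0$, such that
\begin{equation}\label{init}
R(h_a)-n\lambda+\ell(a)f'(a)>0 .
\end{equation}
Then there are a slab $D$ and a function $u\in C^1(D)$, with $\mu_u=a$ and $\mu_u=b$ on the two boundary components, such that:

\noindent
(1) $0\le\omega_u\le C\omega_0$ on $D$. In particular, $u\in C^{1,\alpha}$ for all $\alpha<1$.

\noindent
(2) On $D\setminus Z$, $u$ is smooth, $\omega_u$ is a K\"ahler metric, and \eqref{scalar} holds.

\noindent
(3) The reduction of $\omega_u$ at level $a$ is $h_a$. The reductions $h_\tau$ solve \eqref{flow}, with $d\tau/dt=\ell(\tau)$, on each interval of regular values. Across each critical value $T$ they are smooth in space and time on $X_T^\circ$. Moreover, $R(h_\tau)>n\lambda-\ell f'$ throughout.

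\noindent
The pair $(D,\omega_u)$ is unique up to the action of $\CC^*$.
\end{theorem}

By \eqref{scal}, condition \eqref{init} is necessary. For any $h_a$, it holds with $f(\tau)=K\tau$ and $K$ large. If $M$ is smooth and the action is free off its fixed set, then all $k_j^\pm=1$ and $n_--n_+=\ell(T)>0$. In that case $n_-\ge2$ is automatic.

\begin{remark}
The analogous statement on a closed manifold, where $\dv_\Omega\xi$ must change sign, is false in general. Suppose that $\Omega$ is a volume form on all of $M$ and that $\mu_0$ attains its maximum along a divisor. Then $\omega_u^m=y_u\Omega$ has no $C^1$ solution which is a smooth K\"ahler metric off the zeros of $\xi$. Indeed, $\det h$ would be the density of $\Omega$. By the divergence theorem, the volume of $X_\tau$ would then be a fixed multiple of $\int_{\mu_u>\tau}(\dv_\Omega\xi)\,\Omega$. As $\tau\to\max\mu_0$ this tends to zero, while the volume of $X_\tau$ tends to that of the divisor.
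\end{remark}

\subsection{A background metric}

We first replace $\omega_0$ by a subsolution which is an exact solution for a short time. We are free to replace $(\omega_0,\mu_0,\Omega)$ by $(\omega_v,\mu_v,e^{-\lambda v}\Omega)$ for a K\"ahler potential $v$ on $M^\circ$, to change the compactification of $M^\circ$, and to change $f$ on $(-\infty,a)$. None of this affects Theorem \ref{main}. Write $\Omega=e^{F^\circ}\omega_0^m$, and let $\dv_0$ be the divergence with respect to $\omega_0^m$.

\begin{lemma}\label{background}
We may assume that $M=M^\circ\cup X_-\cup X_+$ is a cut as in Section \ref{cuts}, that $\ell>0$ on $\mu_0(M)=[a',b']$, and that there are $a'<a_0<a<a_2<b$, with no critical value in $(a',a_2]$, such that:

\noindent
(i) The reduction of $\omega_0$ at level $a$ is $h_a$. Also $y_0e^{F^\circ+f(\mu_0)}\le1$ on $\{a\le\mu_0<b'\}$, with equality on $\{a\le\mu_0\le a_2\}$.

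\noindent
(ii) $\dv_0\xi=-1$ on $X_+$, and $F^\circ$ either extends smoothly across $X_+$, or tends to $+\infty$, or tends to $-\infty$ there.

\noindent
(iii) $\dv_0\xi-\xi(\log y_0+f(\mu_0))>0$ on $\{a'<\mu_0\le a_0\}$.
\end{lemma}

\begin{proof}
The equation $\cE(\psi_0+\varphi)=0$ is a parabolic Monge-Amp\`ere equation on $X_a$. Solve it on a short interval $[a,a_6]$ with initial metric $h_a$, and extend $\varphi$ smoothly to $\tau<a$. By \eqref{scal} and \eqref{init}, $\psi_0+\varphi$ is admissible on $[a',a_6]$ if $a'$ and $a_6$ are close to $a$. Cut at $a'$ and at some $b'$ close to $b$. This preserves admissibility.

Pick $a<a_2<a_3<a_4<a_5<a_6$. Let $\eta(\tau)$ be a cut-off function equal to $1$ for $\tau\le a_3$ and to $0$ for $\tau\ge a_4$. Let $k(\tau)$ be smooth and convex, with $k=0$ for $\tau\le a_2$, $k''>0$ on $[a_3,a_4]$, and $k=\alpha\tau+\alpha'$ for $\tau\ge a_5$. For large $N$,
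$$\psi_1=\psi_0+\eta\varphi-Nk$$
is admissible. For $\tau\ge a_5$ it is the transform of $\Phi_0(z,s-N\alpha)-N\alpha'$. So the corresponding metric continues over the rest of $M$ as the pull-back of $\omega_0$ by an element of $\CC^*$. It is smooth along $X_-$ by Section \ref{cuts}.

In every flow box,
$$\cE(\psi_1)=\cE(\psi_0+\eta\varphi)+N(\ell k'-\lambda k),\qquad (\ell k'-\lambda k)'=\ell k''\ge0 .$$
Hence $\ell k'-\lambda k$ is nonnegative, and has a positive lower bound for $\tau\ge a_3$. The first term vanishes on $[a,a_3]$. It is bounded below for $\tau\ge a_3$, because it tends to $+\infty$ at $Z$ (where $y_0\to0$) and at $X_+$ (where $\psi_\tau\to-\infty$). So $\cE(\psi_1)\ge0$ for $\tau\ge a$ if $N$ is large. Taking this metric as the new $\omega_0$, we get (i).

The function $e^{-\zeta}$ is a local equation for $X_+$, and $\Phi_0-b's$ is smooth there. Hence $F^\circ-(1-\ell(b'))s$ is smooth, which gives (ii). The expression in (iii) equals $y_0(\p_\tau\log\det h-f')$, and $\p_\tau\log\det h$ is bounded near $a'$. So (iii) holds after adding to $f$ a convex function which vanishes on $[a,\infty)$ and has very negative slope on $[a',a_0]$.
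\end{proof}

\section{Solving the scalar equation}

In this section, we prove Theorem \ref{main}. Let $F$ and $\chi\ge0$ be smooth functions on $M$, to be chosen below. For $\epsilon\in(0,1)$, set $c_\epsilon=\log(1+\epsilon\sup e^{F+f(\mu_0)})$. For $\sigma\in[0,1]$ and $\nu$ between $0$ and $\lambda$, consider the equation
\begin{equation}\label{pert}
\cF(u):=\log\frac{\omega_u^m}{\omega_0^m}
-\sigma\left(\log(\epsilon+y_u)+f(\mu_u)+F-c_\epsilon\right)-(\chi-\nu)u=0,
\end{equation}
with $\omega_u>0$. Its linearization at $u$ is $\cL_u=L_u-(\chi-\nu)$, where
$$L_u=P^{i\bar j}\p_i\p_{\bar j}-\sigma f'(\mu_u)\,\xi,\qquad
P^{i\bar j}=g^{i\bar j}-\frac{\sigma\,\xi^i\bar\xi^j}{\epsilon+y_u}>0 ,$$
and $g$ is the metric of $\omega_u$.

The operator $\cF$ is concave. Indeed, up to a factor independent of $g$, $\det g/(\epsilon+y_u)$ is the determinant of the form induced by $g\oplus1$ on $(T^{1,0}M\oplus\CC)/\CC(\xi,\sqrt\epsilon)$. This form is an infimum of affine functions of $g$, and $\log\det$ is concave and increasing. Finally, $f$ is convex.

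\begin{lemma}\label{trace}
Let $u$ solve \eqref{pert} and put $\Lambda=\tr_{\omega_0}\omega_u$. Then
\begin{align}
L_u\mu_u&=\dv_0\xi+\sigma\,\xi F+(\chi-\nu)\,\xi u+u\,\xi\chi,\label{Lmu}\\
L_u(\log\Lambda-Au)&\ge P^{i\bar j}g_{0,i\bar j}+\chi-C_1-C'\,\frac{1+|u|+|\nabla u|}{\Lambda}.\label{Ltr}
\end{align}
Here $A$ and $C_1$ depend only on $\omega_0,\mu_0,f,\lambda$, while $C'$ may also depend on $F$ and $\chi$. Gradients are measured by $\omega_0$.
\end{lemma}

\begin{proof}
We drop the subscript $u$ and write \eqref{pert} as
$$\log\det g-\sigma\log(\epsilon+y)=\log\det g_0+\Psi ,$$
where $\Psi=\sigma(f(\mu)+F-c_\epsilon)+(\chi-\nu)u$. Since $\mu_{\bar j}=g_{i\bar j}\xi^i$, we have $g^{i\bar j}\mu_{i\bar j}=\xi\log\det g+\p_i\xi^i$ and $\xi^i\bar\xi^j\mu_{i\bar j}=\xi y$. Hence $P^{i\bar j}\mu_{i\bar j}=\dv_0\xi+\xi\Psi$, which is \eqref{Lmu}.

For \eqref{Ltr} we follow \cite{Yau} and \cite{Li}. Take normal coordinates for $g_0$ at a point, with $g$ diagonal there, and let $R_{i\bar jk\bar l}$ be the curvature of $g$. By the Cauchy-Schwarz inequality,
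$$\p_k\p_{\bar k}\log(\epsilon+y)
=\frac{|\nabla^g_k\xi|_g^2-R_{k\bar k\xi\bar\xi}}{\epsilon+y}-\frac{|\langle\nabla^g_k\xi,\xi\rangle_g|^2}{(\epsilon+y)^2}
\ge-\frac{R_{k\bar k\xi\bar\xi}}{\epsilon+y}.$$
Therefore $-P^{i\bar j}R_{i\bar jk\bar k}\ge\p_k\p_{\bar k}(\log\det g_0+\Psi)$. It follows that
$$P^{i\bar j}\Lambda_{i\bar j}\ge\sum_{k,q}\frac{P^{i\bar j}\,\p_ig_{k\bar q}\,\p_{\bar j}g_{q\bar k}}{g_{q\bar q}}
+\Delta_0\Psi-C-C\Lambda\,P^{i\bar j}g_{0,i\bar j},$$
where $\Delta_0=g_0^{i\bar j}\p_i\p_{\bar j}$ and $C$ depends only on $\omega_0$. For every $(1,0)$-vector $v$ we have $|\p_v\Lambda|^2\le\Lambda\sum_k|\p_vg_{k\bar k}|^2/g_{k\bar k}$. Since $P$ is a sum of tensors $v\otimes\bar v$, we get
$$P^{i\bar j}(\log\Lambda)_{i\bar j}\ge\frac{\Delta_0\Psi-C}{\Lambda}-C\,P^{i\bar j}g_{0,i\bar j}.$$
Next, $\Delta_0\mu=\xi\Lambda+\sum_kg_{i\bar k}\p_k\xi^i$ and $f''\ge0$. So
$$\Delta_0\Psi\ge\sigma f'(\mu)\,\xi\Lambda+(\chi-C_2)\Lambda-C'(1+|u|+|\nabla u|),$$
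where $C_2$ is independent of $F$ and $\chi$. Finally, since $|\xi u|\le b'-a'$, we have $Lu\le C_3-P^{i\bar j}g_{0,i\bar j}$, with $C_3$ independent of $F$ and $\chi$. Now take $A=C+1$.
\end{proof}

We now choose $F$ and $\chi$. The order of the choices matters. Put $U=\{a<\mu_0<(a+a_2)/2\}$. By the compactness of normalized $\omega_0$-plurisubharmonic functions, there is $C_0$ such that
\begin{equation}\label{sup}
\sup_Mu\le\sup_Uu+\tfrac12(C_0-1)\qquad\text{whenever }\omega_u>0.
\end{equation}
Define $c_1$ and $B$, and then choose $\delta>0$, so that
$$5c_1=\min\{\tfrac12,\ \min_{[a',b']}\ell\},\qquad Bc_1=C_1+|\lambda|+2,$$
$$B\delta\le\tfrac12,\qquad|\lambda|\delta\le c_1,\qquad\delta<b'-b .$$

Let $W$ be a neighborhood of $X_+$ on which $\dv_0\xi\le-\frac12$. Take it so small that backward flow lines of length $2C_0/\delta$ starting in $W$ stay in $\{\mu_0\ge b'-\delta/2\}$. Integrating $\xi u=\mu_u-\mu_0$ along such a line and using the monotonicity of $\mu_u$, we find
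\begin{equation}\label{top}
\mu_u\ge b'-\delta\ \text{ and }\ |\xi u|\le\delta\ \text{ on }W,\qquad\text{if }\omega_u>0,\ 0\le u\le C_0.
\end{equation}

On $\{\mu_0\ge a\}$ let $F=F^\circ$, with the following change if $F^\circ$ is unbounded at $X_+$. In that case put $F=\varrho(F^\circ)$, where $0\le\varrho'\le1$, and $\varrho$ is the identity on a large interval and constant near $\pm\infty$. If the interval is large enough, then $F=F^\circ$ outside $W$ and the inequality in Lemma \ref{background}(i) persists.

Next pick $a'<a_1<a_1'<a_0$ with $a_1'-a'\le\delta/2$. On $\{\mu_0\le a\}$ let
$$F=-f(\mu_0)-\log\left(y_0+k_0(\mu_0)\right),$$
where $k_0\ge0$, $k_0(a')>0$ and $k_0=0$ on $[a_1,\infty)$. Then $F$ is smooth on $M$. Moreover $y_0e^{F+f(\mu_0)}\le1$, with equality on the collar $\mathcal C=\{a_1\le\mu_0\le a_2\}$.

Set $\beta=\dv_0\xi+\xi F$. On $\{\mu_0\ge a\}\setminus W$ it equals $-\ell(\mu_0)$. On $W$ it is a convex combination of $-\ell(\mu_0)$ and $\dv_0\xi$. Together with Lemma \ref{background}(iii), this gives
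\begin{equation}\label{beta}
\beta\le-5c_1\ \text{ on }\{\mu_0\ge a\},\qquad\beta>0\ \text{ on }\{a_1\le\mu_0\le a_0\}.
\end{equation}
So we can choose a nonincreasing function $\chi=\chi(\mu_0)\ge0$, vanishing on $\{\mu_0\ge a\}$ but not identically, such that
\begin{equation}\label{chi}
B(\beta+4c_1)\le\chi/2\qquad\text{on }M.
\end{equation}

With these choices, $\cF(0)\ge0$ on $M$ and $\cF(0)\le c_\epsilon$ on $\mathcal C$. By concavity, every solution of \eqref{pert} satisfies
\begin{equation}\label{conc}
\cL_uu\le0\ \text{ on }M,\qquad\cL_0u\ge-c_\epsilon\ \text{ on }\mathcal C .
\end{equation}

\subsection{The $C^0$-estimate}

\begin{lemma}\label{pin}
Let $I\subset(a_1,a_2)$ be a compact interval and let $\eta>0$. If $(\sigma,\epsilon)$ is close enough to $(1,0)$, then every solution $u\ge0$ of \eqref{pert} satisfies
$$u\le C_0\ \text{ on }M,\qquad u+|\xi u|\le\eta\ \text{ on }\mu_0^{-1}(I).$$
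\end{lemma}

\begin{proof}
We may assume $I\supset[a_0,(a+a_2)/2]$. Let $k$ be a smooth function on $[a_1,a_2]$ which vanishes on $I$, is nonincreasing to the left of $I$ and nondecreasing to the right, and equals a large number $N$ at both end points. By \eqref{beta}, $k'(\mu_0)\beta\le0$. Put $v=e^{B\mu_0+k(\mu_0)}$.

On $\mathcal C$ the coefficients of $\cL_0$ are continuous up to $(\sigma,\epsilon)=(1,0)$. At that parameter, $L_0\mu_0=\beta$ and $P^{i\bar j}\p_i\mu_0\p_{\bar j}\mu_0=0$. So by \eqref{chi},
$$\cL_0v/v=(B+k')\beta-\chi+\nu\le-4Bc_1+|\lambda|\le-2 .$$
Hence $\cL_0v\le-v$ on $\mathcal C$ for $(\sigma,\epsilon)$ near $(1,0)$. At an interior maximum of $u/v$, we get $-c_\epsilon\le\cL_0u\le(u/v)\cL_0v\le-u$. Taking the boundary into account, we obtain
$$u\le e^{B(b'-a')}\left(e^{-N}\sup_Mu+c_\epsilon\right)\qquad\text{on }\mu_0^{-1}(I).$$
For $N$ large and $\epsilon$ small, this and \eqref{sup} give $u\le C_0$. They then show that $u$ is as small as we please on $\mu_0^{-1}(I)$. Along flow lines $u_{ss}=y_u-y_0\ge-C$. Thus the smallness of $u$ over a slightly larger interval implies the smallness of $\xi u$ over $I$.
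\end{proof}

\subsection{The second order estimate}

\begin{proposition}\label{second}
There are $\sigma_0<1$, $\epsilon_0>0$ and $C$ such that, for $\sigma\ge\sigma_0$ and $\epsilon\le\epsilon_0$, every solution $u\ge0$ of \eqref{pert} satisfies
\begin{equation}\label{time}
B\,L_u\mu_u\le\chi-Bc_1
\end{equation}
and $\omega_u\le C\omega_0$.
\end{proposition}

\begin{proof}
We may assume that $(1-\sigma)|\xi F|\le c_1$, and that Lemma \ref{pin} applies with $I=[a_1',a]$ and $\eta=\delta/2$. Since $u\,\xi\chi\le0$, formula \eqref{Lmu} gives
$$L_u\mu_u\le\beta+c_1+(\chi-\nu)\,\xi u .$$
On $\{\mu_0\le a_1'\}$, monotonicity gives $a'\le\mu_u\le a_1'+\delta/2\le a'+\delta$. Hence $|\xi u|\le\delta$ on $\{\mu_0\le a\}$. By \eqref{top}, the same holds on $W$. On these two sets
$$BL_u\mu_u\le B(\beta+2c_1)+\chi/2,$$
and \eqref{time} follows from \eqref{chi}. Elsewhere $\chi=0$, and $\beta-\nu\,\xi u$ lies between $-\ell(\mu_0)$ and $-\ell(\mu_u)$. So it is at most $-5c_1$, and \eqref{time} holds again.

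Subtracting \eqref{time} from \eqref{Ltr}, we get
$$L_u(\log\Lambda-Au-B\mu_u)\ge1-C\,\frac{1+|\nabla u|}{\Lambda}.$$
Since $u$ and $\mu_u$ are bounded, the maximum principle gives
\begin{equation}\label{interp}
\sup\Lambda\le C(1+\sup|\nabla u|).
\end{equation}
By the $W^{2,p}$-estimate for $\Delta_0$ and interpolation, $\sup|\nabla u|\le\eta\sup\Lambda+C_\eta$ for every $\eta>0$. The proposition follows.
\end{proof}

\begin{proposition}\label{exist}
For all small $\epsilon$, equation \eqref{pert} with $\sigma=1$ and $\nu=\lambda$ has a smooth solution $u_\epsilon\ge0$.
\end{proposition}

\begin{proof}
Fix $\epsilon\le\min\{\epsilon_0,B^{-2}\}$. In this proof, constants may depend on $\epsilon$. Bounds on $u$ and $\Lambda$ make \eqref{pert} a concave, uniformly elliptic equation in the complex Hessian, with H\"older continuous data. The Evans-Krylov estimate in the form of \cite{Wa}, \cite{TWWY} and the Schauder estimates then bound all derivatives. We use the continuity method twice.

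First let $\nu=0$, and let $\sigma$ run from $0$, where $u=0$ is a solution, to $1$. Since $\chi\ge0$ and $\chi\not\equiv0$, the operator $\cL_u$ satisfies the maximum principle and is invertible. By \eqref{conc}, $u\ge0$. For $\sigma\ge\sigma_0$, the required bounds are given by Lemma \ref{pin} and Proposition \ref{second}.

For $\sigma\le\sigma_0$, integrating the equation gives $\int e^{\chi u}\omega_0^m\le C$. So $u$ is bounded in $L^1$ on an open set, and hence bounded above on $M$. Consider a maximum point of $\log\Lambda-Au$. By \eqref{Ltr}, either $\Lambda\le C(1+|\nabla u|)$ there, or $(1-\sigma_0)\tr_{\omega_u}\omega_0\le C_1+1$. In the second case,
$$\Lambda\le(\tr_{\omega_u}\omega_0)^{m-1}\,\frac{\omega_u^m}{\omega_0^m}\le C(1+\Lambda)^{\sigma_0},$$
so $\Lambda\le C$ there. In both cases \eqref{interp} holds, and $\Lambda$ is bounded. Thus we reach $\sigma=1$.

Now keep $\sigma=1$ and let $\nu$ run from $0$ to $\lambda$. The set of $\nu$ admitting a nonnegative solution is closed, by Lemma \ref{pin} and Proposition \ref{second}. For such a solution,
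$$P^{i\bar j}\p_i\mu_u\p_{\bar j}\mu_u=\frac{\epsilon y_u}{\epsilon+y_u}\le\epsilon .$$
So by \eqref{time}, $v=e^{B\mu_u}$ satisfies $\cL_uv\le(-Bc_1+B^2\epsilon+|\lambda|)v\le-v$. An operator with a positive strict supersolution satisfies the maximum principle and is invertible. This applies to $\cL_u$ and to all nearby operators. Hence there are solutions for nearby $\nu$, and they are nonnegative by \eqref{conc}. So the set is also open.
\end{proof}

Along a sequence $\epsilon\to0$, $u_\epsilon$ converges in $C^{1,\alpha}$ to a function $u$ with $0\le\omega_u\le C\omega_0$. Write $\mu_\epsilon=\mu_{u_\epsilon}$ and $\mu=\mu_u$. Then $\mu$ is nondecreasing on flow lines. By Lemma \ref{pin}, $u=0$ on $\mathcal C$. It follows that $\mu-a$ and $\mu_0-a$ have the same sign everywhere. By \eqref{top}, the open set
$$O=\{a<\mu<b'-\delta\}$$
is contained in $\{\mu_0>a\}\setminus W$. Thus on $O$,
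\begin{equation}\label{eps}
\omega_{u_\epsilon}^m=(\epsilon+y_{u_\epsilon})\,e^{f(\mu_\epsilon)-\lambda u_\epsilon-c_\epsilon}\,\Omega .
\end{equation}

\subsection{Regularity off the zeros of $V$}

The main point is to rule out segments of flow lines on which $\mu$ is constant.

Take a flow box and a compact interval $J_0$ such that $\overline{\BB}\times\{s\in J_0\}$ maps into $O$. Let $\Phi$, $\psi$, $h$ and $s(z,\tau)$ refer to $u_\epsilon$. By \eqref{eps},
\begin{equation}\label{epsleg}
\det h=(1+\epsilon s_\tau)\exp\left(-\ell s-\lambda\psi+f+H-c_\epsilon\right).
\end{equation}
We have $h\le(\Phi_{i\bar j})\le C$, and $|\Phi_{is}|^2\le\Phi_{i\bar i}\Phi_{ss}\le C\Phi_{ss}$. Therefore, wherever $s\in J_0$,
\begin{equation}\label{unif}
C^{-1}\le h\le C,\qquad s_\tau\ge C^{-1},\qquad|\p_zs|^2\le Cs_\tau ,
\end{equation}
with $C$ independent of $\epsilon$. Differentiating \eqref{epsleg} in $\tau$ gives
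\begin{equation}\label{heat}
\ell s_\tau-h^{i\bar j}s_{i\bar j}-\frac{\epsilon}{1+\epsilon s_\tau}\,s_{\tau\tau}=f'(\tau).
\end{equation}

For $J=[s_1,s_2]\subset J_0$, let $S(z,\tau)$ be the truncation of $s(z,\tau)$ to $J$. That is, $S=s_1$ if $\tau\le\mu_\epsilon(z,s_1)$, $S=s_2$ if $\tau\ge\mu_\epsilon(z,s_2)$, and $S=s$ otherwise. Integrating the last inequality of \eqref{unif} along a segment, as in \cite{LY}, we get
\begin{equation}\label{LY}
S(z',\tau')\ge S(z,\tau)-C\,\frac{|z-z'|^2}{\tau'-\tau}\qquad(\tau'>\tau).
\end{equation}

\begin{lemma}\label{growth}
Let $T\in(a,b')$, $N\ge1$ and $\eta>0$. There are $\kappa,r_0>0$, independent of $J$, with the following property for $r\le r_0$ and $\epsilon\le r^4$. Let $v$ be $S-s_1$ or $s_2-S$. Suppose that $v>0$ on $\{|z|\le2Nr,\ |\tau-T|\le2r^2\}$. Suppose also that $v(\cdot,T-2r^2)\ge\eta$ on a ball of radius $r/N$ whose center satisfies $|z_0|\le Nr$. Then $v(0,T\pm r^2)\ge\kappa$.
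\end{lemma}

\begin{proof}
We use a standard barrier (cf. \cite{KS}). Replace $z$ by $rz$ and put $\tau=T+r^2t$. By \eqref{heat}, where $0<v<s_2-s_1$,
$$\mathcal Pv:=\ell v_t-h^{i\bar j}v_{i\bar j}-\epsilon'v_{tt}\ge-Cr^2,\qquad0\le\epsilon'\le r^2 .$$
Let $z(t)$ move smoothly along the segment from $z_0/r$, at $t=-2$, to $0$, for $t\ge-1$. Put
$$q=(1-N^2|z-z(t)|^2)_+,\qquad w=\eta e^{-A(t+2)}q^3 .$$
If $A$ is large, then
$$\ell w_t-h^{i\bar j}w_{i\bar j}\le\eta e^{-A(t+2)}\,q\left(-A\ell q^2+C_Nq-C^{-1}(1-q)\right)\le0 .$$
Let $k(t)$ be smooth and nondecreasing, with $k=0$ for $t\le1$ and $k(2)=\eta$. For $A'$ large and independent of $r$, the function $\tilde w=w-k-A'r^2(t+2)$ satisfies $\mathcal P\tilde w<-Cr^2$. Also $\tilde w\le v$ on the entire boundary of the cylinder.

At a negative interior minimum of $v-\tilde w$ we would have $0<v<\eta\le s_2-s_1$ and $\mathcal P(v-\tilde w)\le0$, which is impossible. So $v\ge\eta e^{-3A}-3A'r^2$ at $z=0$, $t=\pm1$.
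\end{proof}

\begin{proposition}\label{strict}
In $O$, the function $\mu$ is strictly increasing along every nonconstant flow line.
\end{proposition}

\begin{proof}
Suppose that $\mu=T$ on a maximal nontrivial interval of the line $z=0$, where $a<T<b'-\delta$. In each case below, $J_0$ and $\BB$ are fixed first. Then we choose $N$, $\gamma$, $r$ and $\epsilon$, in this order.

\emph{Case 1: the interval has a finite upper end $s^*$.} Choose $\eta>0$ such that it contains $[s^*-2\eta,s^*]$. Take $J=[s^*-2\eta,s^*+\gamma]$ and $v=s^*+\gamma-S$. Since $\mu(0,s^*+\gamma)>T$, $v$ is positive on the cylinder of Lemma \ref{growth} for small $r$ and $\epsilon$.

For small $\epsilon$ we also have $S(0,T-r^2)=s^*-2\eta$. By \eqref{LY}, $v(z,T-2r^2)\ge\eta$ for $|z|\le r/N$, provided that $N^2\ge C/\eta$. So $v(0,T+r^2)\ge\kappa$. But $S(0,T+r^2)>s^*$ for small $\epsilon$, that is, $v(0,T+r^2)<\gamma$. This is a contradiction if $\gamma<\kappa$.

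\emph{Case 2: the interval is unbounded above.} Then the line converges to a point $p\in Z$ with $\mu_0(p)=T$. Its backward limit has a smaller value of $\mu=\mu_0$. So the interval is $[s_*,\infty)$ with $s_*$ finite.

Near $p$, the line lies in $\{x^+=0,\ x^0=0\}$. Since $n_-\ge2$, we can choose the flow box so that the $z_1$-axis lies in this set as well. This axis is contracted to $p$, so $|\p/\p z_1|_{\omega_0}\to0$ uniformly on it as $s\to\infty$. Let $J_0$ be a small neighborhood of $[s_*,s_*+2]$, and let $C$ be the constant in \eqref{unif} and \eqref{LY}. By Proposition \ref{second}, we can fix $s'>s_*+2$, independent of $\epsilon$, such that
\begin{equation}\label{small}
\Phi_{1\bar1}(\cdot,s')\le\frac1{2C}\qquad\text{on the $z_1$-axis}.
\end{equation}

Let $N^2\ge C$. Take $J=[s_*-\gamma,s_*+2]$ and $v=S-s_*+\gamma$, where $\gamma<\min\{1,\kappa\}$ and $\kappa$ corresponds to $N$ and $\eta=1$. Since $\mu(0,s_*-\gamma)<T$, we have $v>0$ on $\{|z|\le2Nr,\ |\tau-T|\le3r^2\}$ for small $r$ and $\epsilon$. Put $\tau_r=T-3r^2$.

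We claim that $S(z,\tau_r)<s_*+2$ for all $|z|\le Nr$. If this fails at $z_0$, then \eqref{LY} gives $v(\cdot,T-2r^2)\ge1$ on the ball of radius $r/N$ about $z_0$. So $v(0,T-r^2)\ge\kappa$. But $S(0,T-r^2)<s_*$ for small $\epsilon$, so $v(0,T-r^2)<\gamma$. This proves the claim.

Hence $s(z,\tau_r)\in J$ and $\psi_{1\bar1}(z,\tau_r)\ge1/C$ for $|z|\le Nr$. On the disc $|z_1|\le Nr$ of the $z_1$-axis, consider
$$Q=\Phi(\cdot,s')-\tau_rs'-\psi(\cdot,\tau_r)\ge0 .$$
By \eqref{small}, $Q+|z_1|^2/2C$ is superharmonic, so $Q(0)\ge N^2r^2/2C$. On the other hand, $\mu_\epsilon(0,s')\to T$. So for small $\epsilon$,
$$Q(0)=\int_{s(0,\tau_r)}^{s'}\left(\mu_\epsilon(0,s)-\tau_r\right)ds\le4r^2(s'-s_*+1).$$
Since $s'$ and $C$ do not depend on $N$, this is a contradiction for large $N$.
\end{proof}

\begin{proposition}\label{smooth}
On $O\setminus Z$, $u$ is smooth, $\omega_u>0$, and \eqref{scalar} holds.
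\end{proposition}

\begin{proof}
We now write $\psi_\epsilon,s_\epsilon$ for the functions attached to $u_\epsilon$, and $\psi,s$ for those attached to $u$. By Proposition \ref{strict}, $(z,s)\mapsto(z,\mu)$ is a local homeomorphism. On small cylinders in its image, $s_\epsilon\to s$ and $\psi_\epsilon\to\psi$ uniformly. So $\psi_\tau=-s$ is continuous. By \eqref{unif}, $C^{-1}\le\psi_{i\bar j}\le C$. In particular, $\psi\in W^{2,1}_{p,\rm loc}$ for all $p<\infty$.

The functions $\p_\tau s_\epsilon$ are positive and bounded in $L^1$, so $\epsilon\,\p_\tau s_\epsilon\to0$ in $L^1$. The Monge-Amp\`ere operator is continuous under uniform limits \cite{BT}. We can therefore pass to the limit in \eqref{epsleg}. This gives $\cE(\psi)=0$ almost everywhere and, by continuity in $\tau$, in the weak sense on each slice.

The difference quotients of $\psi$ in $\tau$ are bounded. They solve linear uniformly parabolic equations with bounded right sides. By the Krylov-Safonov estimate \cite{KS}, $\psi_\tau$ is H\"older continuous. By \cite{Wa}, a plurisubharmonic function with bounded Laplacian and with positive H\"older continuous Monge-Amp\`ere density satisfies interior $C^{2,\alpha}$-estimates. This applies to each $\psi(\cdot,\tau)$, uniformly in $\tau$. By interpolation, $\psi_{i\bar j}$ is also H\"older continuous in $\tau$. The parabolic Schauder estimates, applied to difference quotients, now show that $\psi$ is smooth.

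Finally, $-\psi_{\tau\tau}\ge C^{-1}$ by \eqref{unif}. So $\psi$ is admissible, and its inverse transform is smooth and strictly plurisubharmonic.
\end{proof}

Set $D=\{a\le\mu\le b\}$. Recall that $b<b'-\delta$ and that $u=0$ near the level $a$. So $D$ is a slab, and (1) and (2) of Theorem \ref{main} hold. Part (3) follows from Lemma \ref{background}(i) and Lemma \ref{corr}.

\subsection{Uniqueness}\label{unique}

Let $(D,u)$ and $(D',u')$ be two solutions, with transforms $\psi$ and $\psi'$. At $\tau=a$ these differ by a constant. Adding a multiple of $\ell(\tau)$ to $\psi'$ preserves the equation $\cE=0$, and moves $(D',\omega_{u'})$ by an element of $\CC^*$. So we may assume that $w=\psi-\psi'$ vanishes at $\tau=a$. By the maximum principle, $\ell(\tau)^{-1}\sup_{X_\tau}|w|$ is nonincreasing on each interval of regular values.

Regard $w$ as a function on $D\setminus Z$. We claim that it extends continuously to $D$. Given $x$, let $x'$ be the point on its flow line with $\mu_{u'}(x')=\mu_u(x)$. If $x\to p\in Z$, then $x'\to p$ by Lemma \ref{box}. By the definition of the transforms as minima,
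$$(u-u')(x)\le w(x)\le(u-u')(x').$$
So $w(x)\to(u-u')(p)$, as claimed.

If $w=0$ below a critical level $T$, then $w=0$ on that level by continuity. Hence $\sup_{X_\tau}|w|\to0$ as $\tau\downarrow T$, and $w=0$ on the next interval. By induction, $w\equiv0$. This completes the proof of Theorem \ref{main}. \qed

\section{Finite-time singularities}

\subsection{Gromov-Hausdorff limits at a critical level}

Let $T\in(a,b)$ be a critical value, and let $Z_T$ be the part of $Z$ at level $T$. Denote by $d_\tau$ the distance of $h_\tau$. For $\tau=T$, this is the length distance on $X_T^\circ$.

\begin{theorem}\label{GH}
In the situation of Theorem \ref{main}, the metric completion $\hat X$ of $(X^\circ_T,h_T)$ is compact, and $(X_\tau,h_\tau)\to\hat X$ in the Gromov-Hausdorff sense as $\tau\downarrow T$. If $Z_T$ is finite, then $\hat X$ is homeomorphic to $X_T$, and the same convergence holds as $\tau\uparrow T$.
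\end{theorem}

\begin{proof}
We estimate radial and angular directions separately, as in \cite{SW} and \cite{So}. Take a box about $p\in Z_T$, and let $k=\min k_j^\pm$. By Theorem \ref{main}(1),
$$g\le C\sum_\pm r_\pm^{2k}\left(\frac{dr_\pm^2}{r_\pm^2}+|d\theta^\pm|^2\right)+C|dx^0|^2 .$$
Given $\delta\in(0,1)$, let $\rho_0\le\delta$ be as in Lemma \ref{box}, and let $|\tau-T|\le\rho_0$. Then $(\rho,\theta^\pm,x^0)$, with $0<\rho\le\rho_0$, are coordinates on the level $\mu=\tau$. The $h_\tau$-length of a vector is at most the $g$-length of any vector congruent to it modulo the flow line. Choose the representative which does not change the larger of $r_\pm$. Since the smaller one is at most $\sqrt\rho$, we get
\begin{equation}\label{cone}
h_\tau\le C\left(\rho^{k-2}d\rho^2+\delta^{2k}\left(|d\theta^+|^2+|d\theta^-|^2\right)+|dx^0|^2\right).
\end{equation}
The spheres are connected. So the part of $X_\tau$, or of $X_T^\circ$, given by $\rho<\rho_0$ and $|x^0|<\delta$ has diameter at most $C(\delta^{k/2}+\delta)$.

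Cover $Z_T$ by finitely many such sets. Their complement is a compact subset of $X_T^\circ$, independent of $\tau$, on which $h_\tau\to h_T$ smoothly. Hence for each $\eta>0$ there is a finite subset of $X_T^\circ$ which is $\eta$-dense for all $d_\tau$ with $\tau$ near $T$, including $d_T$. In particular, $\hat X$ is compact. It remains to show that $d_\tau(x,x')\to d_T(x,x')$ for $x,x'\in X_T^\circ$. Smooth convergence gives $\limsup d_\tau(x,x')\le d_T(x,x')$.

Suppose that $Z_T$ is finite. Take an $h_\tau$-minimizing path from $x$ to $x'$. For each $p\in Z_T$ in turn, replace the part between its first and last visits to the above neighborhood of $p$ by an $h_T$-short path. The number of replacements is independent of $\delta$, so this gives the reverse inequality from both sides. The diameter bound also shows that $\hat X$ is obtained by adding one point for each $p$, so $\hat X=X_T$.

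Now let $Z_T$ be arbitrary and let $\tau\downarrow T$. Cover $Z_T$ by the interiors of finitely many fixed boxes, and remove from $X_T$ the sets $\{\rho<\rho_0,\ |x^0|<1\}$. By \eqref{cone}, the $h_T$-areas of their boundaries tend to $0$ with $\delta$, since at least one angular direction survives in the quotient by $S^1$. Smooth the characteristic function of the remaining set. We obtain functions $\phi\in C_c^\infty(X_T^\circ)$ with $0\le\phi\le1$, equal to $1$ on any given compact set, and with $\int|\nabla\phi|\,h_T^n$ arbitrarily small.

After rescaling the metrics by factors tending to $1$, we may assume that $\p_th=-\Ric(h)$ and that the critical time is $t=T$. By Theorem \ref{main}(3), $R\ge-C$. Put $q=d_T(x,\cdot)$, which is bounded. For $T<t_1<t_2$, let $v$ solve $\p_tv=h^{i\bar j}v_{i\bar j}$ with $v(t_1)=\phi q$, where $\phi=1$ on fixed balls about $x$ and $x'$.

Fix $\eta>0$. On the ball about $x'$ the metrics are uniformly smooth. So we can use the barriers $q(x')\pm(\eta/2+A|z|^2+A'(t-t_1))$ there, and likewise at $x$. They show that $|v(t_2)-q|\le\eta$ at $x$ and $x'$ for all $t_2$ close to $T$, independently of $\phi$ and $t_1$. Fix such a $t_2$.

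Along a Ricci flow, $|\nabla v|$ is a subsolution of the heat equation (cf. \cite{MT}). Therefore
$$|\nabla v|(x'',t_2)\le\int|\nabla(\phi q)|\,\mathcal H(x'',t_2;\cdot,t_1)\,h_{t_1}^n ,$$
where $\mathcal H$ is the heat kernel. In its second pair of variables, $\mathcal H$ has mass one and solves $-\p_t\mathcal H=h^{i\bar j}\mathcal H_{i\bar j}-R\mathcal H$. Since $R\ge-C$, the maximum principle gives $\mathcal H\le C(t_2)$ for all $x''$ and all $t_1\le(T+t_2)/2$. Choosing first $\phi$ and then $t_1$ close to $T$, we get $|\nabla v(t_2)|\le1+\eta$ everywhere. Thus
$$d_T(x,x')-2\eta\le(1+\eta)\,d_{t_2}(x,x'),$$
and the theorem is proved.
\end{proof}

\subsection{Flips and blow-downs}

Let $\omega(t)$ solve $\p_t\omega=-\Ric(\omega)$ on a compact K\"ahler manifold $X$, with maximal time $T<\infty$. Suppose that the limiting class is $\pi^*[\omega_Y]$, where $\pi:X\to Y$ is a bimeromorphic morphism onto a normal K\"ahler space. Let $E$ be its exceptional set. We call $\pi$ \emph{standard} if, over a neighborhood of each point of $\pi(E)$, it is isomorphic to the product of a ball with the contraction of the zero section in
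$$\bigoplus_{j=1}^{n_+}\mathcal O_{\CC\mathbb P^{n_--1}}(-e_j),\qquad n_+\ge1,\quad e_j\ge1,\quad d:=n_--\sum e_j>0 .$$
Equivalently, $X$ is locally the quotient of $\{x^-\ne0\}\subset\CC^{n_-}\times\CC^{n_+}\times\BB$ by the $\CC^*$-action with weights $(-1,\dots,-1;e_1,\dots,e_{n_+};0)$. Let $X^+\to Y$ be the orbifold given locally by the quotient of $\{x^+\ne0\}$. If $n_+\ge2$, this is the flip of $\pi$. If $n_+=1$, then $X^+=Y$, and the case $e_1=1$ is the blow-down to a smooth center of codimension $n_-$.

\begin{corollary}\label{flips}
If $\pi$ is standard, then for $t$ near $T$ the flow is the reduction of a $V$-soliton as in Theorem \ref{main}, with $X_t=X$ for $t<T$ and $X_t=X^+$ for $t>T$. The resulting flow on $X^+$ continues $\omega(t)$ smoothly on $X\setminus E$. As $t\to T$ from either side, the flow converges in the Gromov-Hausdorff sense to the metric completion of $(X\setminus E,\omega(T))$, which is homeomorphic to $Y$.
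\end{corollary}

\begin{proof}
We use the usual presentation of a flip by a $\CC^*$-action (cf. \cite{Th}). Let $K_X^\times$ be the canonical bundle minus its zero section, with $w\in\CC^*$ acting by $w^{-1}$. Let $\vartheta$ be its tautological $n$-form. In the local model put
$$\xi=\frac1d\left(\sum e_jx_j^+\frac{\p}{\p x_j^+}-\sum x_j^-\frac{\p}{\p x_j^-}\right).$$
The form $\iota_\xi(dx^-\wedge dx^+\wedge dx^0)$ identifies $\{x^-\ne0\}/\mathbb Z_d$ with $K_X^\times$. Add the sets $\{x^-=0\}/\mathbb Z_d$. They have codimension $n_-\ge2$, so the transition maps extend by Hartogs' theorem. We obtain an orbifold $M$ with a $\CC^*$-action and a map $\Pi:M\to Y$. The form $d\vartheta$ is nowhere zero in the uniformizing charts, and has weight $-1$. So $\Omega=|d\vartheta|^2$ satisfies \eqref{hyp} with $\lambda=0$ and $\ell=1$.

Cover $Y$ by finitely many open sets of two kinds. Over those meeting $\pi(E)$, use the local model and put $G_i=|x^-|^2+|x^+|^2$. Over the others, trivialize $K_X^\times$ and put $G_i=|w|^2+|w|^{-2}$. With a partition of unity $\phi_i$ on $Y$, set $G=\sum(\phi_i\circ\Pi)G_i$. The function $\xi G$ is proper, since each $\xi G_i$ tends to $\pm\infty$ at the two ends of the action. On the kernel of $\Pi^*\omega_Y$ we have $\ddb G=\sum\phi_i\ddb G_i>0$. Hence for small $\delta$,
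$$\omega_0=\Pi^*\omega_Y+\delta\,\ddb G,\qquad\mu_0=T+\delta\,\xi G$$
are a K\"ahler form and its moment map near the compact set $\{|\xi G|\le1\}$. We cut at $T\pm\delta$, and take $a=T-\delta/2$ and $b=T+\delta/2$.

For $\tau<T$ the quotient is $X$. If $e^{\gamma(z)}$ is the local density of a volume form on $X$, then $s+\gamma$ is a global function on $K_X^\times$. So $\psi_0$ is the sum of a potential of $\pi^*\omega_Y$, the term $(\tau-T)\gamma$, and a global function. The reduced class is therefore
$$\pi^*[\omega_Y]+2\pi(T-\tau)c_1(X)=[\omega(\tau)].$$
Apply Theorem \ref{main} with $h_a=\omega(a)$ and $f=K\tau$, $K$ large. By the uniqueness of the smooth flow, $h_t=\omega(t)$ for $a\le t<T$.

Theorem \ref{GH} gives the convergence as $t\downarrow T$. If $\pi(E)$ is finite, it also gives the remaining statements. In general, at a volume-noncollapsed first singular time of a compact K\"ahler-Ricci flow, the limit as $t\uparrow T$ exists and is homeomorphic to $Y$ \cite[Theorem 1.2]{JS}. It is isometric to the metric completion of the smooth part \cite[Theorem A.1]{LZ}. This completes the proof.
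\end{proof}

By the argument of Section \ref{unique}, the potentials of this flow are continuous across $T$. So for projective $X$ and rational classes it is the continuation of Song and Tian, by the uniqueness proved in \cite{ST}.

\begin{remark}\label{index}
Theorem \ref{main} fails if $n_-=1$ is allowed. Let $X$ be a compact orbifold curve with one point of order two, and let $Y$ be the underlying smooth curve. Near that point, $K_X^\times=\{x^-\ne0\}\subset\CC^2$ with weights $(-2,1)$. Add the line $x^-=0$ and construct $\omega_0$ as above. Then all the other hypotheses hold. The area of $X$ is positive at time $T$, so the orbifold flow on $X$ extends smoothly past $T$. Thus $s=-\psi_\tau$ stays bounded, and $\{a\le\mu_u<T\}$ is relatively compact in $K_X^\times$. But (2) would force $\mu_u<T$ along the whole flow line which converges to the origin.
\end{remark}

\section{Further directions}

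We mention three things which are not proved here.

First, \eqref{C11} bounds the complex Hessian of $u$. This is the second order estimate sought in \cite[Section 4.2]{LT}, but we do not know whether the full real Hessian is bounded at $Z$.

Second, a general flip is a variation of quotients of a space $M$ with worse than quotient singularities. Lemma \ref{trace} uses a curvature bound for $\omega_0$, and does not apply there. We have also treated only circle actions, whereas over regular values \cite{LT} allows tori.

Third, when $Z_T$ has positive dimension, Theorem \ref{GH} gives only the limit from the right. Extending \cite{JS} and \cite{LZ} to orbifolds would give the limit from the left at every critical level.

\end{document}
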